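\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\makeatletter
\def\subsection{\@startsection{subsection}{2}%
  \z@{.5\linespacing\@plus.7\linespacing}{.5\linespacing}{\normalfont\bfseries}}
\def\subsubsection{\@startsection{subsubsection}{3}%
  \z@{.5\linespacing\@plus.7\linespacing}{-.5em}{\normalfont\bfseries}}
\makeatother

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb A}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\sM}{\mathsf M}
\newcommand{\tM}{\widetilde{\mathsf M}}
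\newcommand{\bt}{\mathbf t}
\newcommand{\Mbar}{\overline M}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title[Quantum Lefschetz for arbitrary divisors]{The quantum Lefschetz theorem for arbitrary smooth divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a genus zero quantum Lefschetz theorem for a smooth divisor $D$ in a smooth projective variety $X$, with no positivity assumption on $D$ or on $X$. The theorem matches points of Givental's cones of $X$ and of $D$. In curve classes meeting $D$ non-negatively, the point for $D$ is a hypergeometric modification of the restriction of the point for $X$. In the other classes, the point for $X$ is a hypergeometric modification of the Gysin image of the point for $D$. The result extends to all strata of a simple normal crossings divisor.

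When $X$ is Fano we deduce that the classical hypergeometric formula in terms of the $J$-function of $X$ holds for every transverse intersection of smooth divisors, nef or not. This last statement fails for weak Fano manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety and let $i: D \hookrightarrow X$ be a smooth divisor. The quantum Lefschetz problem asks how the genus zero Gromov--Witten invariants of $D$ are related to those of $X$. For nef $D$ the answer is a well-known hypergeometric formula. In this article we give the answer for arbitrary $D$.

\subsection{The quantum Lefschetz principle}

\subsubsection{The nef case}
The genus zero invariants of $X$ are encoded in Givental's cone $\CL_X$. Its points are series $F=\sum_\beta F_\beta q^\beta$, indexed by effective curve classes, with coefficients in $H^*(X)[z,z^{-1}]$. The part of $F$ which is polynomial in $z$ may be chosen freely, and the polar part is then a generating function of descendant invariants. The simplest point is the $J$-function $J_X$. If $D$ is nef, then
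\begin{equation}\label{classical}
\sum_\beta q^\beta \; i^*J_{X,\beta}\prod_{k=1}^{D\cdot\beta}(D+kz)
\end{equation}
is a point of $\CL_D$. In this form the theorem is due to Coates and Givental \cite{CG}. It was preceded by work of Givental \cite{Gi1}, \cite{Gi2}, Lian--Liu--Yau \cite{LLY}, Kim \cite{Ki}, Lee \cite{Le} and Gathmann \cite{Ga}.

The proof in \cite{CG} uses the \textit{convexity} of $\CO(D)$, that is, the vanishing of $H^1(C,f^*\CO(D))$ for all genus zero stable maps $f:C\to X$. Convexity allows one to write the virtual class for $D$ as an Euler class on the space of maps to $X$ (\cite{KKP}).

\subsubsection{Earlier results without convexity}
On an orbifold even an ample line bundle can fail to be convex, and the Euler class formula can then be false \cite{CGIJJM}. This problem was addressed by Gu\'er\'e \cite{Gu} and by J.~Wang \cite{Wa1}, \cite{Wa2}. The most general result known to us for an arbitrary ambient space is that of \cite{Wa2}. It applies to Deligne--Mumford stacks, but it requires the line bundles to be semi-positive, and on a manifold such bundles are convex.

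Quasimap wall-crossing (\cite{CFK}, \cite{Zh}) does allow equations of negative degree, but it needs a presentation of the target as a suitable GIT quotient. For a general manifold $X$, the case in which $D$ meets some rational curve negatively has to our knowledge remained open. It includes exceptional divisors and the boundary divisors of many moduli spaces.

\subsection{Main results -- Arbitrary divisors}

When $D\cdot\beta<0$, the usual reading of the product in \eqref{classical} asks us to divide by $D$. There is also a more serious difficulty. If $D$ is a $(-2)$-curve in a surface and $\beta=[D]$, then $J_{X,\beta}=0$ while $J_{D,\beta}\neq0$, so no multiple of the first can give the second.

We therefore let the formula change direction according to the sign of $d=D\cdot\beta$. For $F\in\CL_X$ and $G\in\CL_D$ we consider the \textit{Lefschetz relations}
\[
G_\beta=i^*F_\beta\prod_{0<k\leq d}(D+kz)\quad (d\geq0),
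\qquad
F_\beta=i_*G_\beta\prod_{d<k<0}(D+kz)\quad (d<0).
\]

\begin{thmA}
Let $D$ be any smooth divisor in $X$. If two points $F\in\CL_X$ and $G\in\CL_D$ satisfy the Lefschetz relations modulo negative powers of $z$, then they satisfy them exactly.
\end{thmA}

Such pairs always exist. One may prescribe the polynomial part of $F_\beta$ when $d\geq0$ and that of $G_\beta$ when $d<0$, and there is exactly one solution. The precise statements are Theorems \ref{main} and \ref{snc}. They also allow auxiliary variables of arbitrary weight, through which any cohomology class of $D$ can be inserted, and several transverse divisors.

Negative weights play a role similar to that of the negative contact orders in the relative theory of Fan, Wu and You \cite{FWY}. For the relative mirror theorem in the nef case see \cite{FTY}. We will not use relative invariants.

\subsection{Main results -- Fano manifolds}

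If $X$ is Fano, a degree count shows that the simplest solution has $F=J_X$. The relations can then be solved for $i_*G$.

\begin{thmB}
Let $X$ be a Fano manifold, let $D_1,\dots,D_r$ be smooth divisors meeting transversally, and let $\iota:Y\hookrightarrow X$ be their intersection. Then there is a point $I_Y\in\CL_Y$ with
\[
\iota_*I_Y\ =\ \sum_\beta q^\beta\,J_{X,\beta}\,\prod_{j=1}^r\frac{\prod_{k\leq D_j\cdot\beta}(D_j+kz)}{\prod_{k<0}(D_j+kz)} .
\]
If $Y$ is connected and $-K_X-\sum D_j$ is nef, then $I_Y$ equals the $J$-function of $Y$ after a mirror transformation.
\end{thmB}

See Theorem \ref{fano} and its corollaries for the details. The example of the $(-2)$-curve shows that it is not enough to assume that $-K_X$ is nef and big.

\subsection{Proof via the deformation to the normal cone}

Let $W\to\BA^1$ be the degeneration of $X$ to the normal cone of $D$. It carries a $\BG_m$-action whose fixed locus consists of one copy of $X$ and one copy of $D$. From $F$ and $G$ we build explicit series on these two loci. As long as the Lefschetz relations hold, these series are the restrictions of a point of the equivariant cone of $W$. In a minimal degree where the relations fail, the failure produces an equivariant class on $W$. This class is polynomial in the equivariant parameter, and its explicit form then forces it to vanish.

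The space $W$ was used to compare the invariants of $X$ and $D$ by Fan and Lee \cite{FL}. Related spaces, and auxiliary weighted variables, appear in \cite{Wa2}, and Iritani \cite{Ir} uses the same degeneration to study blow-ups. The analysis of the poles in $z$ follows Givental \cite{Gi1} and Brown \cite{Br}; see also \cite{IK}. In non-negative degrees our series is the usual $I$-function of a blow-up, as in \cite{CLS}. What is new is its continuation to negative degrees by classes supported on divisors of $W$, together with an induction that treats $X$ and $D$ at the same time.

\subsection{Structure of the article}

Section \ref{cone} collects the facts about Givental's cone that we need. Sections \ref{statements1} and \ref{statements2} contain the precise theorems and some examples. In Section \ref{proofs1} we apply virtual localization to $W$. In Section \ref{proofs2} we prove the Lefschetz relations, and in Section \ref{proofs3} we treat the Fano case.

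\subsection{Conventions and notation}

We work with complex varieties and in genus zero; orbifolds are not considered. Varieties may be disconnected or empty. We fix a supercommutative $\BQ$-algebra $K$ and write $H(S)$ for the even part of $H^*(S,\BQ)\otimes K$. This allows odd classes to be inserted without signs; the reader may take $K=\BQ$. A divisor, its class, and the restrictions of its class are denoted by the same letter. We write $\NE(S)\subset H_2(S,\BZ)$ for the monoid of effective curve classes.

For a series in $z$, the symbols $[\;]_+$ and $[\;]_-$ denote the parts with non-negative and with negative exponents. For a class $a$ and an integer $n$ we put
\[
\{a\}_n=\prod_{k=1}^n(a+kz)^{-1}\quad(n\geq0),\qquad
\{a\}_n=\prod_{k=n+1}^{0}(a+kz)\quad(n<0).
\]
We set $1/n!=0$ for $n<0$, so that $\{0\}_n=1/(n!\,z^n)$ for every $n$.

\section{Givental's cone}\label{cone}

\subsection{Degrees and weights}

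\subsubsection{Degree monoids}
A \textit{degree monoid} is a submonoid $\sM$ of an abelian group, together with an additive map $|\cdot|:\sM\to\BZ_{\geq0}$ which has finite fibers and vanishes only at $0$. We write $\mu'\preceq\mu$ if $\mu-\mu'\in\sM$, and $\mu'\prec\mu$ if moreover $\mu'\neq\mu$. Our series are formal sums of monomials $q^\mu$ with $\mu\in\sM$. Adjoining a variable means replacing $\sM$ by $\sM\times\BZ_{\geq0}$.

A variety $S$ is \textit{graded by} $\sM$ if we are given an additive map $\NE(S)\to\sM$ with finite fibers. We use the same letter for a curve class and its image. A closed subvariety of $S$ inherits a grading.

\subsubsection{Weights}\label{weights}
A \textit{weight} for a divisor or line bundle $L$ on $S$ is an additive map $w:\sM\to\BZ$ such that $w(\beta)=L\cdot\beta$ on $\NE(S)$, and such that $|w(\mu)|\leq C|\mu|$ for some integer $C$.

The main example is $\sM=\NE(X)\times\BZ_{\geq0}^m$, with $|\cdot|$ given by an ample class on the first factor and by the sum of the coordinates on the second. A weight is then given by assigning an arbitrary integer to each of the $m$ auxiliary variables.

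\subsection{The cone}

\subsubsection{Definition}
Let $S$ be smooth, projective and graded by $\sM$. Let $F=\sum F_\mu q^\mu$ with $F_\mu\in H(S)[z,z^{-1}]$ and $F_0=z$. The \textit{input} of $F$ is $\bt(z)=[F]_+-z$. We say that $F\in\CL_S$ if
\begin{equation}\label{coneeq}
[F]_-=\sum_{\beta,n}\frac{q^\beta}{n!}\,\ev_{0*}\Bigl(\frac{\prod_{j=1}^n\ev_j^*\bt(-\psi_j)}{z-\psi_0}\cap[\Mbar_{0,n+1}(S,\beta)]^{\vir}\Bigr),
\end{equation}
where the terms with $\beta=0$ and $n<2$ are omitted. This is the cone of \cite{CG} after the substitution $z\mapsto-z$.

If the input is a series $\tau$ independent of $z$, the corresponding point is denoted $J_S(\tau)$. We put $J_S=J_S(0)=\sum J_{S,\beta}\,q^\beta$.

\subsubsection{Triangularity}\label{triangular}
Since $\bt_0=0$, the coefficient of $q^\mu$ on the right of \eqref{coneeq} involves only the $\bt_{\mu'}$ with $\mu'\prec\mu$. Hence, for a point of the cone, $[F_\mu]_-$ is determined by the $F_{\mu'}$ with $\mu'\prec\mu$.

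\subsubsection{Twisted cones}
Let $T=\BG_m$ and $H_T^*(\mathrm{pt})=\BQ[\lambda]$. Let $T$ act trivially on $S$, and with non-zero weights on a vector bundle $N$ over $S$. Let $N_{0,n+1,\beta}$ be the $K$-theory class on $\Mbar_{0,n+1}(S,\beta)$ with fiber $R\Gamma(C,f^*N)$ at $f:C\to S$.

The \textit{twisted cone} $\CL_{S,N}$ is defined by inserting the ratio of equivariant Euler classes $\ev_0^*\eu(N)/\eu(N_{0,n+1,\beta})$ in \eqref{coneeq}. Here we allow $F_\mu\in H(S)[\lambda^{\pm1}](\!(z)\!)$, which makes sense because the $\psi_j$ are nilpotent. Triangularity holds as before. A summand of $N$ whose underlying bundle is trivial does not change the twisted cone.

\subsection{Recollections}

We use three known results. The first is the standard form of the string, divisor and dilaton equations (see \cite{CG}).

\begin{lemma}\label{flows}
Let $F\in\CL_S$.
\begin{itemize}
\item[(a)] Let $c\in K$ be even and let $\rho\in H^2(S,\BQ)$. Let $w:\sM\to\BQ$ be additive, with $w(\beta)=\rho\cdot\beta$ on $\NE(S)$. Then, for a new variable $t$,
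\[
\sum_\mu \exp\bigl(t(c+\rho+w(\mu)z)/z\bigr)F_\mu q^\mu\ \in\ \CL_S .
\]
\item[(b)] If $A$ is a scalar series with constant term $1$, then $AF\in\CL_S$.
\end{itemize}
\end{lemma}

The second is contained in the proofs of \cite[Theorem 2]{CG} and \cite[Theorem 4.6]{CCIT}; see also \cite{Gi3} and \cite[Section 2]{IK}.

\begin{lemma}\label{operators}
Let $F\in\CL_S$ depend on variables $t_1,\dots,t_k$, and let $s$ be a finite set of new variables. Let $P\in\BQ[y_1,\dots,y_k,z][\![s]\!]$ vanish at $s=0$. Then
\[
\exp\bigl(P(z\partial_{t_1},\dots,z\partial_{t_k},z)/z\bigr)F\ \in\ \CL_S .
\]
\end{lemma}

The third is the genus zero quantum Riemann--Roch theorem of \cite{CG}, in the normalization of \cite[Section 4]{CCIT}. Let $\epsilon$ be a new variable, and let $\mathbf c$ be the multiplicative class which takes the value $(1+\epsilon c_1)^{-1}$ on line bundles. With $B_k(x)$ the Bernoulli polynomials, put
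\[
g(x)=\sum_{k\geq1}\frac{(\epsilon z)^k}{k(k+1)}\,B_{k+1}(-x/z).
\]

\begin{theorem}[Coates--Givental]\label{qrr}
Let $L$ be a line bundle on $S$ and let $F\in\CL_S$. Then $\exp(g(c_1(L)))F$ satisfies equation \eqref{coneeq} with the class $\mathbf c(L_{0,n+1,\beta})/\ev_0^*\mathbf c(L)$ inserted.
\end{theorem}

The next statement is usually given for $F=J_S(\tau)$. We repeat the argument of \cite{CG} and \cite{CCIT} in the generality we need.

\begin{proposition}\label{twist}
Let $L$ be a line bundle on $S$ with $c_1(L)=\rho$, on which $T$ acts through $\kappa=\pm\lambda$. Let $w$ be a weight for $L$, and let $F\in\CL_S$. Then the expansion at $z=0$ of
\[
\sum_\mu\{\kappa+\rho\}_{w(\mu)}\,F_\mu q^\mu
\]
lies on $\CL_{S,L}$.
\end{proposition}

\begin{proof}
We have $zg(x)\in\epsilon\,\BQ[x,z][\![\epsilon]\!]$. Apply $\exp(-g(z\partial_t))$ to the series of Lemma \ref{flows}(a), with $c=0$, and set $t=0$. By Lemma \ref{operators},
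\[
\sum_\mu\exp\bigl(-g(\rho+w(\mu)z)\bigr)F_\mu q^\mu\ \in\ \CL_S .
\]
Now apply Theorem \ref{qrr}. The identity $B_{k+1}(y+1)-B_{k+1}(y)=(k+1)y^k$ gives $g(x-z)-g(x)=-\log(1+\epsilon x)$. Hence $\exp(g(\rho)-g(\rho+wz))$ lies in $H(S)[\epsilon][\![z]\!]$, and for $\epsilon=1/\kappa$ it equals $\kappa^{w}\{\kappa+\rho\}_w$.

The class $L_{0,n+1,\beta}$ has rank $1+w(\beta)$. So the class defining $\CL_{S,L}$ is $\kappa^{-w(\beta)}$ times the class in Theorem \ref{qrr}. The substitution $q^\mu\mapsto\kappa^{-w(\mu)}q^\mu$ finishes the proof.
\end{proof}

\section{Statements of theorems -- Arbitrary divisors}\label{statements1}

In this section $X$ is a smooth projective variety graded by $\sM$.

\subsection{One divisor}

Let $i:D\hookrightarrow X$ be a smooth divisor and let $d:\sM\to\BZ$ be a weight for it. For $n\in\BZ$ put
\[
h_n(D)=\prod_{k=1}^n(D+kz)\quad(n\geq0),\qquad
h_n(D)=\prod_{k=n+1}^{-1}(D+kz)\quad(n<0).
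\]
The \textit{defect} of a pair of series $(F,G)$ in degree $\mu$ is
\[
\Delta_\mu=\begin{cases}
G_\mu-h_{d(\mu)}(D)\,i^*F_\mu&\text{if } d(\mu)\geq0,\\
F_\mu-h_{d(\mu)}(D)\,i_*G_\mu&\text{if } d(\mu)<0.
\end{cases}
\]
The \textit{Lefschetz relation} in degree $\mu$ is the equation $\Delta_\mu=0$. It always holds for $\mu=0$.

\begin{theorem}\label{main}
Let $F\in\CL_X$, let $G\in\CL_D$, and let $\mu\neq0$. If $\Delta_{\mu'}=0$ for all $\mu'\prec\mu$, then $\Delta_\mu$ is a polynomial in $z$.
\end{theorem}

Theorem A follows by induction on $|\mu|$.

\subsection{Several divisors}

Let $D_1,\dots,D_r$ be smooth divisors meeting transversally. This means that for each $P\subset\{1,\dots,r\}$ the scheme $D_P=\bigcap_{j\in P}D_j$ is smooth of codimension $|P|$, or empty. In particular $D_\emptyset=X$. Let $d_j$ be a weight for $D_j$, and put
\[
R(\mu)=\{\,j: d_j(\mu)<0\,\}.
\]
A family of series $(F^P)_P$ on the varieties $D_P$ is \textit{compatible} if the following holds for all $j\notin P$: the pair $(F^P,F^{P\cup\{j\}})$ satisfies all the Lefschetz relations for the divisor $D_{P\cup\{j\}}\subset D_P$ and the weight $d_j$.

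\begin{theorem}\label{snc}
For each $\mu\neq0$ choose $a_\mu\in H(D_{R(\mu)})[z]$. Then there is a unique compatible family of points $F^P\in\CL_{D_P}$ such that
\[
\bigl[F^{R(\mu)}_\mu\bigr]_+=a_\mu\qquad\text{for all }\mu\neq0 .
\]
\end{theorem}

If the weights take only non-negative values, then $F^\emptyset$ is an arbitrary point of $\CL_X$ and we recover the classical theorem.

\subsubsection{A variable of negative weight}
Let $r=1$, let $x$ be an auxiliary variable of weight $-1$, and let $\gamma\in H(D)$ be any class. Take $a_x=\gamma$ and all other $a_\mu$ zero. Modulo non-zero curve classes, the point on $\CL_D$ is $z\exp(x\gamma/z)$. By the binomial theorem, the relations then give the point $z\exp(i_*\log(1+x\gamma)/z)$ on $\CL_X$. Thus the insertion $x\gamma$ on $D$ corresponds, to leading order, to the insertion $i_*\log(1+x\gamma)$ on $X$.

\section{Statements of theorems -- Fano manifolds}\label{statements2}

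In this section $X$ is connected, $K=\BQ$ and $\sM=\NE(X)$. Invariants of a subvariety are summed over all curve classes with a given image in $\NE(X)$.

\subsection{The hypergeometric formula}

Let $D_1,\dots,D_r$ be as above, and let $\iota:Y\hookrightarrow X$ be their intersection. We assume:
\begin{equation}\label{hyp}
c_1(X)\cdot\beta>0\quad\text{for every }\beta\in\NE(X)\text{ with }R(\beta)\neq\emptyset .
\end{equation}
This holds if $X$ is Fano. It also holds, vacuously, if all the $D_j$ are nef.

\begin{theorem}\label{fano}
Assume \eqref{hyp}, and let $(F^P)$ be the family of Theorem \ref{snc} with all $a_\mu=0$. Then $F^\emptyset=J_X$. In particular, the coefficients of $J_{X,\beta}$ are Gysin images of classes on $D_{R(\beta)}$. The point $I_Y=F^{\{1,\dots,r\}}$ of $\CL_Y$ satisfies
\begin{equation}\label{formula}
\iota_*I_Y\ =\ \sum_\beta q^\beta\,J_{X,\beta}\,\prod_{j=1}^r\frac{\prod_{k\leq D_j\cdot\beta}(D_j+kz)}{\prod_{k<0}(D_j+kz)} .
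\end{equation}
\end{theorem}

\subsection{Consequences}

We continue to assume \eqref{hyp}.

\begin{corollary}[Mirror formula]\label{mirror}
Suppose that $Y$ is non-empty and connected and that $-K_X-\sum D_j$ is nef. Then $[I_Y]_+=Az+B$, where $A$ is a scalar series and $B$ has coefficients in $H^0(Y)\oplus H^2(Y)$, and
\[
I_Y=A\cdot J_Y(B/A).
\]
The series $A$ and $B$, and hence $\iota_*J_Y(B/A)$, are determined by $J_X$ in each of the following cases:
\begin{itemize}
\item[(i)] $r=1$;
\item[(ii)] $-K_X-\sum D_j$ is ample, in which case $A=1$ and $B$ is scalar;
\item[(iii)] $\iota_*$ is injective on $H^2(Y,\BQ)$.
\end{itemize}
\end{corollary}

\begin{corollary}[Reconstruction]\label{reconstruction}
Suppose that the ring $H^*(Y,\BQ)$ is generated by $\iota^*H^2(X,\BQ)$. Then $J_X$, the classes $D_j$ and the map $\iota^*$ determine all genus zero descendant invariants of $Y$.
\end{corollary}

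For a connected variety $S$ put $p_\beta(S)=\sum_k\langle\psi^k\,\mathrm{pt}\rangle^S_{0,1,\beta}$ for $\beta\neq0$, and $p_0(S)=1$. The series $\sum p_\beta(S)q^\beta$ is the \textit{quantum period} of $S$.

\begin{corollary}[Quantum periods]\label{period}
Let $r=1$, let $D$ be non-empty and connected, and let $-K_X-D$ be ample. Choose $\ell\in H_2(X,\BQ)$ with $D\cdot\ell=1$, and write $d=D\cdot\beta$. Then
\[
e^{B}\sum_\beta p_\beta(D)\,q^\beta=\sum_{d\geq0}d!\;p_\beta(X)\,q^\beta
+\sum_{d<0}\frac{(-1)^{d+1}}{(-d-1)!}\,\bigl\langle\psi^{c_1(X)\cdot\beta-1}\,\ell\bigr\rangle^X_{0,1,\beta}\;q^\beta .
\]
\end{corollary}

The first sum on the right is the familiar one. The second is absent when $D$ is nef.

\subsection{Hirzebruch surfaces}

Let $X=\mathbb F_k$, let $D$ be the section with $D^2=-k$, and let $p\in H^2(D)$ be the class of a point.

\subsubsection{The case $k=1$}
Let $\phi$ be the class of a fiber. For $\beta=aD+b\phi$ we have $D\cdot\beta=b-a$, and by \cite{Gi2}
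\[
J_{X,\beta}=z\,\{\phi\}_a^2\,\{D\}_{b-a}\,\{D+\phi\}_b .
\]
For either sign of $b-a$, formula \eqref{formula} gives $I_{D,\beta}=z\{p\}_a^2/(b!\,z^b)$. Thus $I_D=\exp(q^\phi/z)J_{\BP^1}$, in agreement with Corollary \ref{mirror}.

\subsubsection{The case $k\geq2$}
Take all $a_\mu=0$ in Theorem \ref{snc} and let $\beta=[D]$. Then $G_\beta=z(p+z)^{-2}$, and
\[
F_\beta=i_*\Bigl(z(p+z)^{-2}\prod_{j=1}^{k-1}(-kp-jz)\Bigr).
\]
This is a polynomial in $z$; for $k=2$ it equals $-D$. So $J_{X,\beta}=0$, and the invariants of $D$ appear in the input of $F$.

Every point of $\CL_D$ has polar part $z(p+z)^{-2}$ in degree $\beta$, so no point satisfies \eqref{formula}. Taking $k=2$, we see that the strict inequality in \eqref{hyp} cannot be weakened.

\section{Proofs I --- Localization on the degeneration}\label{proofs1}

In this section and in Subsections \ref{models}--\ref{proofmain} we keep the notation of Theorem \ref{main}.

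\subsection{The degeneration}

\subsubsection{Divisors and fixed loci}
Let $W$ be the blow-up of $X\times\BA^1$ along $D\times\{0\}$, and let $p:W\to X$ be the projection. Let $T$ act on $\BA^1$ with tangent weight $\lambda$ at the origin, and hence on $W$. There are three invariant divisors:
\begin{itemize}
\item the strict transform $U\cong D\times\BA^1$ of $D\times\BA^1$;
\item the strict transform $V\cong X$ of $X\times\{0\}$;
\item the exceptional divisor $E$, which is a $\BP^1$-bundle over $D$.
\end{itemize}
The divisors $U$ and $V$ are disjoint, and $E$ meets $V$ transversally in $D\subset X$. The fixed locus is $V\sqcup Z$, where $Z=U\cap E\cong D$.

In equivariant cohomology $U+E=p^*D$ and $V+E=\lambda$. With
\[
\chi=\lambda-D,
\]
the restrictions to the fixed loci are therefore
\begin{equation}\label{table}
(U,V,E)|_V=(0,\ \chi,\ D),\qquad (U,V,E)|_Z=(-\chi,\ 0,\ \lambda).
\end{equation}
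The normal bundle $N_V$ is $\CO(-D)$ with weight $\lambda$. The normal bundle $N_Z$ is the sum of $\CO_D(D)$ with weight $-\lambda$ and a trivial line bundle with weight $\lambda$.

\subsubsection{Degrees}
Choose $C\geq0$ with $|d(\mu)|\leq C|\mu|$ for all $\mu$, and put
\[
\tM=\bigl\{(\mu,u,v)\in\sM\times\BZ^2:\ u-v=d(\mu),\ u\geq-C|\mu|\bigr\}.
\]
This is a degree monoid for the function $(C+1)|\mu|+u$. It contains every triple with $u-v=d(\mu)$ such that $u\geq0$ or $v\geq0$.

To a complete curve $\Gamma\subset W$ we assign the triple $(p_*\Gamma,\,U\cdot\Gamma,\,V\cdot\Gamma)$. An irreducible curve cannot lie in both $U$ and $V$, so the triple lies in $\tM$. The triple bounds the degree of $\Gamma$ for an ample class, so we obtain a grading of $W$ by $\tM$. Curves in $V$ have $u=0$, and curves in $Z$ have $v=0$. A fiber of $E\to D$ has degree
\[
\phi=(0,1,1).
\]
The elements of $\tM$ with $\mu=0$ are the $k\phi$ with $k\geq0$.

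\subsubsection{The equivariant cone}
Since $W$ is projective over $\BA^1$, the evaluation maps of $\Mbar_{0,n}(W,\cdot)$ are proper. Hence \eqref{coneeq} makes sense in equivariant cohomology \textit{without inverting $\lambda$}. Any input $\bt=\sum_{\nu\neq0}\bt_\nu q^\nu$ with $\bt_\nu\in H_T(W)[z]$ thus defines a series
\[
\CF=\sum_{\nu\in\tM}\CF_\nu q^\nu,\qquad \CF_\nu\in H_T(W)(\!(z^{-1})\!).
\]
We call $\CF$ a point of $\CL_W$, and we write $\CF^V$ and $\CF^Z$ for its restrictions to the fixed loci.

\subsection{The recursion}

\subsubsection{Rational functions}
By a \textit{rational function} on $V$ we mean an element of the ring obtained from $H(X)[\lambda^{\pm1}][z,z^{-1}]$ by inverting $z+\chi/k$ for all $k\geq1$. On $Z$ we use $H(D)$ and invert the elements $z-\chi/k$.

Since $D$ is nilpotent, $\chi$ is a unit. A rational function therefore has expansions at $z=0$ and at $z=\infty$, and either one determines it. A rational function on $V$ can be evaluated at $z=\chi/k$, and one on $Z$ at $z=-\chi/k$.

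\subsubsection{Edge terms}
For $k\geq1$ put
\begin{equation}\label{ck}
c_k=\frac1k\cdot\frac{\prod_{j=1}^{k-1}(D+j\chi/k)}{(-1)^k\,(k!)^2\,(\chi/k)^{2k}} .
\end{equation}
Let $\Phi=(\Phi^V,\Phi^Z)$ be a pair of series over $\tM$ whose coefficients are rational functions. Define
\begin{align*}
\mathcal E^V_\nu(\Phi)&=\sum_{k\geq1}\frac{\chi\,c_k}{z+\chi/k}\;i_*\Phi^Z_{\nu-k\phi}(-\chi/k),\\
\mathcal E^Z_\nu(\Phi)&=\sum_{k\geq1}\frac{-\lambda\chi\,c_k}{z-\chi/k}\;i^*\Phi^V_{\nu-k\phi}(\chi/k).
\end{align*}
Coefficients with index outside $\tM$ are zero, so the sums are finite. We say that $\Phi$ \textit{satisfies the recursion in degree $\nu$} if $\Phi^S_\nu-\mathcal E^S_\nu(\Phi)$ is a Laurent polynomial in $z$ for both $S=V$ and $S=Z$.

\begin{proposition}\label{localization}
Let $\CF\in\CL_W$.
\begin{itemize}
\item[(a)] The coefficients of $\CF^V$ and $\CF^Z$ are expansions at $z=\infty$ of rational functions. The pair $(\CF^V,\CF^Z)$ satisfies the recursion in every degree.
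\item[(b)] For $S=V$ and $S=Z$, the expansion of $\CF^S$ at $z=0$ lies on $\CL_{S,N_S}$.
\end{itemize}
\end{proposition}

\begin{proof}
We apply the virtual localization formula \cite{GP}, as in \cite{Gi1} and \cite{Br}. The formula for $W$ is the restriction to an open substack of the formula for the blow-up of $X\times\BP^1$.

\smallskip
\noindent\textit{Step 1: Fixed maps.}
A $T$-fixed stable map has image in $V\cup E$. Each component either maps to $V\sqcup Z$ or is an \textit{edge}. An edge is a cover, of some degree $k$, of a fiber of $E\to D$, totally ramified over the two fixed points.

The restriction to $S$ of the right side of \eqref{coneeq} is $\eu(N_S)$ times the sum of the contributions of those fixed loci on which the marked point $x_0$ maps to $S$. Accordingly we write
\begin{equation}\label{split}
\CF^S=z+\bt|_S+\mathsf A^S+\mathsf B^S .
\end{equation}
Here $\mathsf A^S$ collects the loci where $x_0$ is an endpoint of an edge. The term $\mathsf B^S$ collects those where the component containing $x_0$ maps to $S$. On loci of the second kind $\psi_0$ is nilpotent. So each coefficient of $\mathsf B^S$ is a polynomial in $z^{-1}$ without constant term.

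\smallskip
\noindent\textit{Step 2: Loci of the first kind.}
Edges of degree $k$ form a $\mu_k$-gerbe over $D$. The tangent lines of an edge at its ends in $V$ and in $Z$ have classes $\chi/k$ and $-\chi/k$.

In $K$-theory, $T_W|_E$ is the sum of the pull-back of $T_D$, of $T_{E/D}$, and of $\CO_E(E)$. The first summand gives only fixed deformations. The second has degree $2k$ on the edge, and its $H^0$ has Chern roots $j\chi/k$ for $-k\leq j\leq k$. The root with $j=0$ cancels the automorphisms of the edge which fix both ends. The third summand has degree $-k$ and restricts to $D$ at the end in $V$. Its $H^1$ therefore has Chern roots $D+j\chi/k$ for $0<j<k$. Including the factor $1/k$ from the gerbe, the edge contributes $c_k$.

Let $S'$ be the other fixed locus, and let $\zeta$ be the class of the tangent line at the end in $S'$. Thus $\zeta=-\chi/k$ if $S=V$, and $\zeta=\chi/k$ if $S=Z$. In both cases $\psi_0=\zeta$. There are three possibilities for the end in $S'$.
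\begin{itemize}
\item It is an unmarked smooth point. The extra automorphism contributes $\zeta$.
\item It is a marked point. Its $\psi$-class is $-\zeta$, so it contributes $\bt(\zeta)|_{S'}$.
\item It is a node. The rest of the curve is then an arbitrary fixed stable map with a distinguished point in $S'$. The node contributes $\eu(N_{S'})/(\zeta-\psi)$, where $\psi$ is the class at that point. The sum over all such maps is $(\mathsf A^{S'}+\mathsf B^{S'})(\zeta)$.
\end{itemize}
By \eqref{split}, these contributions add up to $\CF^{S'}(\zeta)$.

This class is pulled back from $S'$ to the space $D$ of edges, multiplied by $c_kq^{k\phi}/(z-\zeta)$, pushed forward to $S$, and multiplied by $\eu(N_S)$. The map $D\to Z$ is the identity and the map $D\to V$ is $i$. Moreover $\eu(N_V)=\chi$ and $\eu(N_Z)=-\lambda\chi$. Hence $\mathsf A^S_\nu=\mathcal E^S_\nu(\CF)$, which proves (a).

\smallskip
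\noindent\textit{Step 3: Loci of the second kind.}
Consider the largest connected subcurve which contains $x_0$ and maps to $S$. It defines a stable map to $S$, whose deformations normal to $S$ contribute $1/\eu((N_S)_{0,n+1,\beta})$.

Each of its special points other than $x_0$ is either an original marked point, or a node at which a fixed map of the first kind is attached. An original marked point contributes $\bt(-\psi)|_S$. A node contributes $\eu(N_S)/(-\psi-\psi')$, where $\psi'$ is the class on the attached branch. Summing over the possible branches gives $\mathsf A^S(-\psi)$.

Thus $\mathsf B^S$ is the right side of the twisted cone equation for the input $\bt|_S+\mathsf A^S$. This input is regular at $z=0$, so \eqref{split} proves (b).
\end{proof}

\section{Proofs II --- The Lefschetz relations}\label{proofs2}

\subsection{The model series}\label{models}

For $a\leq b+1$ write
\[
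\Pi_a^b=\prod_{j=a}^b(D+jz).
\]
Let $F$ and $G$ be series over $\sM$ on $X$ and on $D$, not necessarily on the cones. For $\nu=(\mu,u,v)$ with $u-v=d(\mu)=d$ we define
\begin{align}
\Phi^V_\nu&=F_\mu\cdot\frac{\Pi_{1-v}^{d}}{u!\,z^u}\cdot\{\chi\}_v, \label{phiV}\\
\Phi^Z_\nu&=G_\mu\cdot\frac{\prod_{j=1-v}^{0}(\lambda+jz)}{v!\,z^v}\cdot\{-\chi\}_u. \label{phiZ}
\end{align}
It is understood that $\Phi^V_\nu=0$ if $u<0$, and that $\Phi^Z_\nu=0$ if $v<0$. In particular both vanish for $\nu\notin\tM$. We call $\Phi=(\Phi^V,\Phi^Z)$ the \textit{model series} of $(F,G)$.

\begin{lemma}\label{modelcone}
If $F\in\CL_X$ and $G\in\CL_D$, then the expansion of $\Phi^S$ at $z=0$ lies on $\CL_{S,N_S}$, for both $S=V$ and $S=Z$.
\end{lemma}

\begin{proof}
Put $y=q^\phi$. Apply Lemma \ref{flows}(a) with $\rho=D$, $w=d$ and $c=0$, and substitute $t=\log(1+y)$. This shows that
\[
\sum_\mu(1+y)^{D/z+d(\mu)}F_\mu\,q^{(\mu,0,-d(\mu))}
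=\sum_{u\geq0}F_\mu\frac{\Pi^{d(\mu)}_{1-v}}{u!\,z^u}\,q^{(\mu,u,v)}
\]
lies on $\CL_V$. The function $v$ is a weight for $N_V$. Proposition \ref{twist} now gives the claim for $V$.

For $Z$, adjoin a polynomial variable $c$ to $K$. Lemma \ref{flows}(a) with $\rho=0$ and $w=0$ shows that
\[
(1+y)^{c/z}\sum_\mu G_\mu\,q^{(\mu,d(\mu),0)}
=\sum_{v\geq0}G_\mu\frac{\prod_{j=1-v}^0(c+jz)}{v!\,z^v}\,q^{(\mu,u,v)}
\]
lies on $\CL_Z$. Apply Proposition \ref{twist} to $\CO_D(D)$, with $\kappa=-\lambda$ and the weight $u$. Then set $c=\lambda$. The trivial summand of $N_Z$ does not affect the cone.
\end{proof}

\subsection{Consequences of one Lefschetz relation}

In this subsection we fix $\mu$, put $d=d(\mu)$, and assume that $\Delta_\mu=0$. We do not assume that $F$ and $G$ lie on the cones.

\begin{lemma}\label{modelrec}
The model series satisfies the recursion in every degree $\nu=(\mu,u,v)$.
\end{lemma}

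\begin{proof}
\noindent\textit{Step 1: Preliminaries.}
Both $i_*i^*$ and $i^*i_*$ are multiplication by $D$. For either sign of $d$, the relation $\Delta_\mu=0$ therefore implies
\begin{align}
F_\mu\,\Pi_a^d&=i_*G_\mu\,\Pi_a^{-1}&&\text{for } a\leq\min(0,d+1),\label{rel1}\\
G_\mu\,\Pi_a^k&=i^*F_\mu\,\Pi_a^d\,\Pi_1^k&&\text{for } k\geq1,\ a\leq\min(k,d)+1.\label{rel2}
\end{align}
Indeed, for $d\geq0$ we have $i_*G_\mu=F_\mu\Pi_0^d$, which gives \eqref{rel1}, and \eqref{rel2} follows from $\Pi_1^d\Pi_a^k=\Pi_a^d\Pi_1^k$. For $d<0$, \eqref{rel1} is immediate, and \eqref{rel2} follows from $i^*F_\mu=G_\mu\Pi_{d+1}^0$.

Next let $\zeta$ be a unit, let $k\geq1$ and let $n\in\BZ$. Directly from the definition of $\{\;\}_n$,
\begin{equation}\label{evals}
(z-\zeta)\{-k\zeta\}_n\Big|_{z=\zeta}=\frac{(-1)^{k-1}}{k!\,(n-k)!\,\zeta^{n-1}},
\qquad
\{k\zeta\}_{n-k}\Big|_{z=\zeta}=\frac{k!}{n!\,\zeta^{n-k}} .
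\end{equation}

Apart from powers of $z$, the denominators in \eqref{phiV} and \eqref{phiZ} are products of linear factors whose roots are units and differ by units. By partial fractions, it is enough to compare the coefficients of $1/(z-\zeta)$ in $\Phi^S_\nu$ and in $\mathcal E^S_\nu(\Phi)$. Here $\zeta=-\chi/k$ for $S=V$, and $\zeta=\chi/k$ for $S=Z$. In the next two steps all expressions are evaluated at $z=\zeta$.

\smallskip
\noindent\textit{Step 2: The poles on $V$.}
Let $\zeta=-\chi/k$, so that $\lambda=D-k\zeta$. By \eqref{evals}, both coefficients vanish unless $u\geq0$ and $v\geq k$. In that case
\[
(z-\zeta)\Phi^V_\nu=F_\mu\,\Pi_{1-v}^d\cdot\frac{(-1)^{k-1}}{u!\,k!\,(v-k)!\,\zeta^{u+v-1}} .
\]
On the other side we have
\[
\chi c_k=\frac{(-1)^{k-1}\,\Pi_{1-k}^{-1}}{(k!)^2\,\zeta^{2k-1}},\qquad
\Phi^Z_{\nu-k\phi}=G_\mu\,\Pi_{1-v}^{-k}\cdot\frac{k!}{u!\,(v-k)!\,\zeta^{u+v-2k}} .
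\]
So the required identity $(z-\zeta)\Phi^V_\nu=\chi c_k\,i_*\Phi^Z_{\nu-k\phi}$ follows from \eqref{rel1} with $a=1-v$.

\smallskip
\noindent\textit{Step 3: The poles on $Z$.}
Let $\zeta=\chi/k$, so that $\lambda=D+k\zeta$. Both coefficients vanish unless $v\geq0$ and $u\geq k$. In that case
\[
(z-\zeta)\Phi^Z_\nu=G_\mu\,\Pi_{k+1-v}^k\cdot\frac{(-1)^{k-1}}{v!\,k!\,(u-k)!\,\zeta^{u+v-1}} .
\]
On the other side we have
\[
-\lambda\chi c_k=\frac{(-1)^{k-1}\,\Pi_1^k}{(k!)^2\,\zeta^{2k-1}},\qquad
\Phi^V_{\nu-k\phi}=F_\mu\,\Pi_{k+1-v}^d\cdot\frac{k!}{v!\,(u-k)!\,\zeta^{u+v-2k}} .
\]
The required identity follows from \eqref{rel2} with $a=k+1-v$.
\end{proof}

\begin{lemma}\label{modellift}
For every $\nu=(\mu,u,v)$ there is an element $I_\nu\in H_T(W)(\!(z^{-1})\!)$ whose restrictions to $V$ and $Z$ are the expansions of $\Phi^V_\nu$ and $\Phi^Z_\nu$ at $z=\infty$.
\end{lemma}

\begin{proof}
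For $a\in H^2_T(W)$, the expansion of $\{a\}_n$ at $z=\infty$ has coefficients in $H_T(W)$. If $d\geq0$ we take
\[
I_\nu=p^*\bigl(F_\mu\Pi_1^d\bigr)\,\{U\}_u\,\{V\}_v\,\{E\}_{-v}.
\]
By \eqref{table} and the relation $G_\mu=i^*F_\mu\Pi_1^d$, its restriction to $Z$ is $\Phi^Z_\nu$. Its restriction to $V$ vanishes for $u<0$. For $u\geq0$ that restriction is $\Phi^V_\nu$, because $\Pi_1^d\{D\}_{-v}=\Pi_{1-v}^d$.

Now let $d<0$. Pull $G_\mu$ back to $E$ and to $U$ along their projections to $D$, and push forward to $W$. Call the resulting classes $G^E$ and $G^U$. Then
\[
G^E|_V=i_*G_\mu,\qquad G^E|_Z=\lambda G_\mu,\qquad G^U|_V=0,\qquad G^U|_Z=-\chi G_\mu .
\]
We take
\[
I_\nu=\begin{cases}
G^E\cdot\prod_{j=1-v}^{-1}(E+jz)\cdot\{U\}_u\{V\}_v&\text{if } v>0,\\[2pt]
G^U\cdot\prod_{j=d+1}^{-1}(U+jz)&\text{if } v=0,\\[2pt]
0&\text{if } v<0.
\end{cases}
\]
In all three cases $I_\nu|_Z=\Phi^Z_\nu$ by \eqref{table}. If $u<0$, which is automatic when $v\leq0$, then $I_\nu|_V=0=\Phi^V_\nu$. If $u\geq0$, then $I_\nu|_V=\Phi^V_\nu$ by \eqref{rel1} with $a=1-v$.
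\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

\begin{proof}
Put $d=d(\mu)$, and let $\Phi$ be the model series of $(F,G)$.

\smallskip
\noindent\textit{Step 1: Correcting the pair.}
Define $(F',G')$ by subtracting $\Delta_\mu q^\mu$ from $G$ if $d\geq0$, and from $F$ if $d<0$. This pair satisfies the Lefschetz relations in all degrees $\mu'\preceq\mu$. Let $\Phi'$ be its model series, and put
\[
\nu_0=(\mu,d,0)\quad\text{if } d\geq0,\qquad \nu_0=(\mu,0,-d)\quad\text{if } d<0 .
\]
We claim that
\begin{equation}\label{same}
\Phi_\nu=\Phi'_\nu\qquad\text{for all }\nu\prec\nu_0 .
\end{equation}
This is clear unless the first entry of $\nu$ is $\mu$, that is, unless $\nu=\nu_0-k\phi$ with $k\geq1$. In that case, if $d\geq0$ then $v<0$, so $\Phi_\nu$ does not involve $G_\mu$. If $d<0$ then $u<0$, so $\Phi_\nu$ does not involve $F_\mu$. This proves \eqref{same}.

In degree $\nu_0$, formulas \eqref{phiV} and \eqref{phiZ} give
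\begin{equation}\label{diff}
\bigl(\Phi^V_{\nu_0}-\Phi'^V_{\nu_0},\ \Phi^Z_{\nu_0}-\Phi'^Z_{\nu_0}\bigr)=
\begin{cases}
\bigl(0,\ \Delta_\mu\{-\chi\}_d\bigr)&\text{if } d\geq0,\\
\bigl(\Delta_\mu\{\chi\}_{-d},\ 0\bigr)&\text{if } d<0.
\end{cases}
\end{equation}

\smallskip
\noindent\textit{Step 2: Comparison with a point of $\CL_W$.}
For $0\neq\nu\preceq\nu_0$, Lemma \ref{modellift} provides a lift $I_\nu$ of $\Phi'_\nu$. Let $\CF\in\CL_W$ be the point with input
\[
\bt=\sum_{0\neq\nu\preceq\nu_0}[I_\nu]_+\,q^\nu ,
\]
and put $\xi_\nu=\CF_\nu-I_\nu\in z^{-1}H_T(W)[\![z^{-1}]\!]$. For a rational function, let $\operatorname{pol}$ denote the polar part of its expansion at $z=0$. We claim that
\begin{equation}\label{compare}
\xi_\nu|_S=\operatorname{pol}\bigl(\Phi^S_\nu-\Phi'^S_\nu\bigr)\qquad\text{for } 0\neq\nu\preceq\nu_0\text{ and } S=V,Z.
\end{equation}

We use induction on $\nu$. By the induction hypothesis and \eqref{same}, the three series $\CF^S$, $\Phi^S$ and $\Phi'^S$ agree in all degrees $\nu'\prec\nu$. In degree zero they all equal $z$.

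Both $\CF$ and $\Phi'$ satisfy the recursion in degree $\nu$, by Proposition \ref{localization}(a) and Lemma \ref{modelrec}. Their edge terms involve only degrees $\nu-k\phi\prec\nu$, so they are equal. Hence $\xi_\nu|_S=\CF^S_\nu-\Phi'^S_\nu$ is a Laurent polynomial in $z$. It contains only negative powers of $z$, and so
\[
\xi_\nu|_S=\operatorname{pol}\CF^S_\nu-\operatorname{pol}\Phi'^S_\nu .
\]
Both $\CF^S$ and $\Phi^S$ lie on $\CL_{S,N_S}$, by Proposition \ref{localization}(b) and Lemma \ref{modelcone}. Triangularity (\ref{triangular}) gives $\operatorname{pol}\CF^S_\nu=\operatorname{pol}\Phi^S_\nu$. This proves \eqref{compare}.

\smallskip
\noindent\textit{Step 3: The case $d\neq0$.}
Put $S=Z$ and $\eta=\{-\chi\}_d$ if $d>0$. Put $S=V$ and $\eta=\{\chi\}_{-d}$ if $d<0$. By \eqref{diff} and \eqref{compare},
\[
\xi_{\nu_0}|_S=\operatorname{pol}(\Delta_\mu\,\eta).
\]
The coefficients on the left are restrictions of equivariant classes on $W$, so they are polynomials in $\lambda$. The coefficients on the right involve only negative powers of $\lambda$. Indeed, this is true of the Taylor coefficients of $\eta$, and $\Delta_\mu$ does not depend on $\lambda$.

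Both sides therefore vanish, so $\Delta_\mu\eta$ is regular at $z=0$. Since $\eta^{-1}$ is a polynomial in $z$, the Laurent polynomial $\Delta_\mu$ is regular at $z=0$ as well.

\smallskip
\noindent\textit{Step 4: The case $d=0$.}
Now $\xi_{\nu_0}|_V=0$ and $\xi_{\nu_0}|_Z=[\Delta_\mu]_-$. Restrict $\xi_{\nu_0}$ to $E$ and push it forward along the $\BP^1$-bundle $E\to D$. The coefficients of the result are polynomials in $\lambda$. By the localization formula, the result equals $[\Delta_\mu]_-/(D-\lambda)$, which involves only negative powers of $\lambda$. Hence $[\Delta_\mu]_-=0$.
\end{proof}

\subsection{Proof of Theorem \ref{snc}}

\begin{proof}
\noindent\textit{Step 1: Solving the relations in one degree.}
Fix $\mu$, and write $R=R(\mu)$ and $h_j=h_{d_j(\mu)}(D_j)$. Think of the subsets $P$ as the vertices of a cube. Along each edge of the cube, the Lefschetz relation expresses the coefficient at the vertex farther from $R$ in terms of the coefficient at the nearer vertex. The relations in degree $\mu$ therefore force
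\begin{equation}\label{cube}
F^P_\mu=\iota_{P*}\bigl(F^R_\mu|_{D_{P\cup R}}\bigr)\prod_{j\in P\triangle R}h_j ,
\end{equation}
where $\iota_P:D_{P\cup R}\to D_P$ is the inclusion and $\triangle$ is the symmetric difference.

Conversely, for any $F^R_\mu$ the classes \eqref{cube} satisfy all the relations in degree $\mu$. For an edge in a direction $j\in R$, this is the functoriality of push-forward. For an edge from $P$ to $P\cup\{j\}$ with $j\notin R$, it is base change: the subvarieties $D_{P\cup R}$ and $D_{P\cup\{j\}}$ of $D_P$ meet transversally.

\smallskip
\noindent\textit{Step 2: Induction on $|\mu|$.}
Suppose that all coefficients in degrees $\mu'$ with $|\mu'|<|\mu|$ have been constructed, and that they satisfy the Lefschetz relations and the cone equations. The cone equation for $D_R$ determines $[F^R_\mu]_-$, and $[F^R_\mu]_+=a_\mu$ is given. Formula \eqref{cube} then determines every $F^P_\mu$. This proves uniqueness.

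For existence we must show that each $F^P_\mu$ satisfies the cone equation for $D_P$ in degree $\mu$. We use a second induction, on $|P\triangle R|$. The case $P=R$ holds by construction. Otherwise choose a neighbor $P'$ of $P$ which is nearer to $R$.

By the induction hypotheses, some point of $\CL_{D_{P'}}$ has coefficients $F^{P'}_{\mu'}$ for all $\mu'\preceq\mu$. Likewise some point $\widehat F\in\CL_{D_P}$ has coefficients $F^P_{\mu'}$ for all $\mu'\prec\mu$. The defect of this pair vanishes in degrees $\mu'\prec\mu$, and in degree $\mu$ it equals $\widehat F_\mu-F^P_\mu$. By Theorem \ref{main} we get $[F^P_\mu]_-=[\widehat F_\mu]_-$. By triangularity, this is the cone equation in degree $\mu$.
\end{proof}

\section{Proofs III --- Fano manifolds}\label{proofs3}

We keep the notation of Section \ref{statements2}. We give $z$ degree $1$ and $H^{2k}$ degree $k$.

\subsection{Homogeneity}

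\begin{lemma}\label{homog}
If all $a_\mu$ vanish, then $F^P_\beta$ is homogeneous of degree
\[
1-\Bigl(c_1(X)-\sum_{j\in P}D_j\Bigr)\cdot\beta .
\]
\end{lemma}

\begin{proof}
We follow the induction in the proof of Theorem \ref{snc}. Let $S=D_{R(\beta)}$. The virtual relative dimension of $\ev_0:\Mbar_{0,n+1}(S,\beta_0)\to S$ is $c_1(S)\cdot\beta_0+n-2$. So if the inputs in lower degrees $\beta'$ have degree $1-c_1(S)\cdot\beta'$, then \eqref{coneeq} produces a term of degree $1-c_1(S)\cdot\beta$. By adjunction, this is the claim for $P=R(\beta)$.

In \eqref{cube}, adding to $R$ an index $j\notin R$ raises the degree by $D_j\cdot\beta$. Removing an index $j\in R$ raises it by $1+(-D_j\cdot\beta-1)=-D_j\cdot\beta$. This gives the claim for all $P$.
\end{proof}

\subsection{Proof of Theorem \ref{fano}}

\begin{proof}
Let $\beta\neq0$ and $R=R(\beta)$. If $R$ is empty, then $[F^\emptyset_\beta]_+=a_\beta=0$. If $R$ is not empty, then by \eqref{cube} the coefficients of $F^\emptyset_\beta$ are Gysin images from $D_R$, so they have degree at least $1$. By Lemma \ref{homog} and \eqref{hyp}, the total degree of $F^\emptyset_\beta$ is at most $0$. Hence only negative powers of $z$ occur. The input of $F^\emptyset$ is therefore zero, which means that $F^\emptyset=J_X$.

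Let $\gamma$ be the push-forward of $F^R_\beta$ to $X$. By \eqref{cube} and the projection formula,
\[
J_{X,\beta}=\gamma\prod_{j\in R}h_j,\qquad \iota_*I_{Y,\beta}=\gamma\prod_{j\notin R}D_jh_j .
\]
Each $h_j$ is invertible in $H(X)[z,z^{-1}]$. The $j$-th factor in \eqref{formula} is $h_j^{-1}$ for $j\in R$, and $D_jh_j$ for $j\notin R$. This proves \eqref{formula}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{mirror}]
By Lemma \ref{homog}, each $I_{Y,\beta}$ has degree at most $1$. This gives the stated form of $[I_Y]_+$. By Lemma \ref{flows}(b), the series $A^{-1}I_Y$ lies on $\CL_Y$. Its input is $B/A$, so it equals $J_Y(B/A)$.

In case (i) we have $[I_{Y,\beta}]_+=a_\beta=0$ whenever $D\cdot\beta<0$. Therefore
\[
Az+B=\sum_{D\cdot\beta\geq0}\bigl[h_{D\cdot\beta}(D)\,i^*J_{X,\beta}\bigr]_+\,q^\beta .
\]
In case (ii), $I_{Y,\beta}$ has degree at most $0$ for $\beta\neq0$, so $A=1$ and $B$ is scalar. The map $\iota_*$ is injective on $H^0(Y)$. In cases (ii) and (iii) we can thus read off $A$ and $B$ from \eqref{formula}.
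\end{proof}

\begin{proof}[Proof of Corollary \ref{reconstruction}]
The map $\iota^*$ is surjective, so $\iota_*$ is injective, and it is given by $\iota_*\iota^*a=a\prod D_j$. Hence \eqref{formula} determines $I_Y$.

We conclude by the argument of \cite{Gi3}. Let $\rho=(\rho_1,\dots,\rho_k)$ be a basis of $H^2(X,\BQ)$. Choose polynomials $P_a$ such that the classes $P_a(\rho)$ restrict to a basis of $H^*(Y,\BQ)$. By Lemmas \ref{flows}(a) and \ref{operators}, the known series
\[
\sum_\beta\exp\Bigl(\frac1z\sum_a s_aP_a\bigl(\rho+(\rho\cdot\beta)z\bigr)\Bigr)I_{Y,\beta}\,q^\beta
\]
lies on $\CL_Y$. Modulo non-zero curve classes, its input is the general class $\tau=\sum s_aP_a(\rho)$.

The coefficient of $q^\beta$ in \eqref{coneeq} then expresses the coefficient of $q^\beta$ in $J_Y(\tau)$ in terms of this series and of descendant invariants of degrees $\beta'\prec\beta$. This determines the primary invariants of degree $\beta$. The descendant invariants of degree $\beta$ follow from the topological recursion relations and the divisor equation. Induction on $|\beta|$ completes the proof.
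\end{proof}

\begin{proof}[Proof of Corollary \ref{period}]
By Corollary \ref{mirror}(ii) and the string equation, $I_D=e^{B/z}J_D$. Let $g_\beta$ be the component of $I_{D,\beta}$ in $H^0(D)$, evaluated at $z=1$. Then $\sum g_\beta q^\beta$ is the left side of the asserted identity.

For $d\geq0$, the Lefschetz relation gives $g_\beta=d!\,p_\beta(X)$. For $d<0$, it shows that the component of $J_{X,\beta}$ in $H^2(X)$, evaluated at $z=1$, is $(-1)^{d+1}(-d-1)!\,g_\beta\,D$. The pairing of this component with $\ell$ is $\langle\psi^{c_1(X)\cdot\beta-1}\ell\rangle^X_{0,1,\beta}$. Solving for $g_\beta$ gives the second sum.
\end{proof}

\end{document}
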